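\documentclass{amsart}
\usepackage{amssymb,latexsym}
\usepackage{amscd,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{them}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{setup}{Set up}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}

\newcommand{\class}[1]{\mathcal{#1}}
\newcommand{\rightperp}[1]{#1^{\perp}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title[Gorenstein projectives over noetherian rings]{Gorenstein projectives and Gorenstein AC-projectives over noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


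\begin{abstract}
We show that every Gorenstein projective module over a commutative noetherian ring is Gorenstein flat, with no hypothesis on Krull dimension or cardinality. In fact, over any module-finite algebra over such a ring, the Gorenstein projectives are exactly the Gorenstein AC-projectives. It follows, in ZFC, that every module over these rings has a special Gorenstein projective precover, and that the Gorenstein projectives are the cofibrant objects of a cofibrantly generated abelian model structure. For commutative noetherian rings we also show that Gorenstein projectivity localizes and satisfies faithfully flat descent. In the other direction, we construct a left and right noetherian domain having a Gorenstein projective module of infinite Gorenstein flat dimension. Its cardinality can be taken to be $\aleph_{\omega}$, which is the least possible.
\end{abstract}

\maketitle

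\section{Introduction}

Let $\Lambda$ be a ring. An exact complex $P$ of projective $\Lambda$-modules is \emph{totally acyclic} if $\Hom_{\Lambda}(P,F)$ is exact for each projective module $F$. The cycles of such complexes are the \emph{Gorenstein projective} modules. The \emph{Gorenstein injective} modules are defined dually. The \emph{Gorenstein flat} modules are the cycles of those exact complexes of flat modules which stay exact after tensoring with any injective right module.

Bravo, Gillespie and Hovey~\cite{bravo-gillespie-hovey} strengthened the first two definitions in order to attach stable module categories to an arbitrary ring. Their Gorenstein AC-injectives and Gorenstein AC-projectives always give abelian model structures. Gillespie~\cite{gillespie-models} carried the injective half of this theory to locally finite dimensionally type $FP_{\infty}$ categories, and Estrada and Gillespie~\cite{estrada-gillespie} have since treated general Grothendieck categories. Over a noetherian ring the injective half recovers the classical theory, because the absolutely clean modules are then just the injective modules. The projective half is different. Over a noetherian ring, a module is \emph{Gorenstein AC-projective} if it is a cycle of an exact complex $P$ of projectives with $\Hom_{\Lambda}(P,F)$ exact for each \emph{flat} module $F$. Does every Gorenstein projective module have this property?

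This is a form of an old question, for which see~\cite{holm} and~\cite{christensen-foxby-holm}: is every Gorenstein projective module Gorenstein flat? The answer is yes for a noetherian ring whose flat modules have finite projective dimension~\cite{holm,christensen-frankild-holm}. That covers commutative noetherian rings of finite Krull dimension~\cite{raynaud-gruson} and noetherian rings of cardinality less than $\aleph_{\omega}$~\cite{gruson-jensen}. Zhang~\cite{zhang-commutative,zhang-two-sided} recently showed that the answer is no for coherent rings, even commutative ones. To our knowledge the noetherian case has remained open, both for commutative and for noncommutative rings. We settle both here.

By a \emph{Noether algebra} we mean an algebra over a commutative noetherian ring $R$ which is finitely generated as an $R$-module. The following is proved in Theorem~\ref{them-totally acyclic} and Corollary~\ref{cor-GP is GF}.

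\begin{them}\label{them-one}
Let $\Lambda$ be a commutative noetherian ring, or more generally a Noether algebra. Then the Gorenstein projective $\Lambda$-modules coincide with the Gorenstein AC-projective modules. In particular, every Gorenstein projective module is Gorenstein flat.
\end{them}

The proof is short, and it makes no attempt to bound the projective dimensions of flat modules. It only tests $P$ against the terms of the \v{C}ech complex of a maximal ideal, which have projective dimension at most one. By local duality this complex is the Matlis dual of a dualizing complex of the completed local ring, and that dualizing complex controls all injective modules over the completion.

A second long-standing problem is the existence of Gorenstein projective precovers. For commutative noetherian rings it was solved by J{\o}rgensen~\cite{jorgensen} in the presence of a dualizing complex, and by Murfet and Salarian~\cite{murfet-salarian} when the Krull dimension is finite. Cort\'es-Izurdiaga and \v{S}aroch~\cite{cortes-saroch} obtained precovers over all rings from a large cardinal hypothesis. A recent list of known cases appears in~\cite[Corollary~3.14]{estrada-iacob-wang}. We combine Theorem~\ref{them-one} with results of~\cite{bravo-gillespie-hovey} and~\cite{saroch-stovicek} to get the following, in Theorem~\ref{them-model structure}, Proposition~\ref{prop-base change} and Theorem~\ref{them-descent}.

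\begin{them}\label{them-two}
Let $\Lambda$ be a Noether algebra over $R$.
\begin{enumerate}
\item Every $\Lambda$-module has a special Gorenstein projective precover. The Gorenstein projectives are the cofibrant objects of a cofibrantly generated abelian model structure on $\Lambda$-modules in which all objects are fibrant.
\item If $M$ is a Gorenstein projective $\Lambda$-module, then $M_{\mathfrak{p}}$ is a Gorenstein projective $\Lambda_{\mathfrak{p}}$-module for each prime $\mathfrak{p}$ of $R$.
\item Let $R \to S$ be a faithfully flat map of commutative noetherian rings. An $R$-module $M$ is Gorenstein projective if and only if the $S$-module $S \otimes_R M$ is.
\end{enumerate}
\end{them}

Sections~\ref{sec-torus} and~\ref{sec-counterexample} show that Theorem~\ref{them-one} does not extend to all noetherian rings. The next result is Theorem~\ref{them-counterexample}.

\begin{them}\label{them-three}
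Let $k$ be a field which is not algebraic over a finite field. There is an explicit $k$-algebra $\Lambda_k$ of countable dimension, which is a left and right noetherian domain, with the following properties.
\begin{enumerate}
\item If $|k| \geq \aleph_{\omega}$, then some Gorenstein projective $\Lambda_k$-module has infinite Gorenstein flat dimension.
\item If $|k| < \aleph_{\omega}$, then every Gorenstein projective $\Lambda_k$-module is Gorenstein flat.
\end{enumerate}
\end{them}

So for the noetherian domain $\Lambda_{\mathbb{C}}$, the statement that Gorenstein projectives are Gorenstein flat is equivalent to $2^{\aleph_0} < \aleph_{\omega}$, and hence is independent of ZFC.

The main step toward Theorem~\ref{them-three} is to find a noetherian domain $B$ whose division ring of fractions $Q$ satisfies $\Ext^i_B(Q,F) = 0$ for all $i \geq 0$ and all free modules $F$. We then tensor $B$ with a small algebra which is not Gorenstein. Dai and Hu~\cite{dai-hu} use the same two-step pattern, starting from a von Neumann regular algebra, to separate Gorenstein injectives from Ding injectives over a coherent ring. The new difficulty is to keep $B$ noetherian. Our $B$ is a quantum torus in infinitely many variables, arranged in commuting blocks of growing size. It combines the generic quantum tori of McConnell and Pettit~\cite{mcconnell-pettit} with the blocks of variables in Nagata's noetherian ring of infinite Krull dimension~\cite[Appendix, Example~1]{nagata}. The vanishing of Ext rests on a version of a computation of Gruson~\cite{gruson} for polynomial rings.

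\section{Preliminaries}\label{sec-preliminaries}

Modules are left modules unless we say otherwise, and a noetherian ring is noetherian on both sides. We write $M^{(\Omega)}$ for the direct sum of copies of $M$ indexed by a set $\Omega$. Hom complexes are formed with products, and tensor products of complexes with direct sums.

\subsection{Exactness of Hom complexes}\label{subsec-hom complexes}

We need two elementary ways to see that an unbounded Hom complex is exact. The second uses the fact that the inverse limit of a countable tower of exact complexes, with surjective transition maps, is exact~\cite[Theorem~3.5.8]{weibel}.

\begin{lemma}\label{lemma-bounded}
Let $P$ be any complex of projective $\Lambda$-modules, and let $X$ and $X'$ be bounded complexes of $\Lambda$-modules.
\begin{enumerate}
\item If $\Hom_{\Lambda}(P,X^i)$ is exact for each term $X^i$ of $X$, then $\Hom_{\Lambda}(P,X)$ is exact.
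\item If $\Hom_{\Lambda}(P,X)$ is exact and $X \cong X'$ in the derived category $\class{D}(\Lambda)$, then $\Hom_{\Lambda}(P,X')$ is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\Hom_{\Lambda}(P,-)$ preserves short exact sequences of complexes. So (1) follows by induction on the number of nonzero terms of $X$.

A bounded exact complex is a finite iterated extension of contractible complexes of the form $0 \to M \xrightarrow{1} M \to 0$. Hence $\Hom_{\Lambda}(P,-)$ takes it to an exact complex. Taking cones, we see that this functor preserves quasi-isomorphisms between bounded complexes. In (2), the complexes $X$ and $X'$ are joined by a zigzag of such maps.
\end{proof}

\begin{lemma}\label{lemma-orthogonal cohomology}
Let $U$ be a projective resolution of a module $Q$ over a ring $B$. Let $Y$ be any complex of $B$-modules such that $\Ext^i_B(Q,H^jY) = 0$ for all $i \geq 0$ and $j \in \Z$. Then $\Hom_B(U,Y)$ is exact.
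\end{lemma}

\begin{proof}
Let $Y(n)$ be the quotient complex $0 \to Y^{-n}/dY^{-n-1} \to Y^{-n+1} \to \cdots$ of $Y$. It is bounded on the left, so the spectral sequence
\[ \Ext^i_B(Q,H^jY(n)) \Longrightarrow H^{i+j}\Hom_B(U,Y(n)) \]
converges. Thus $\Hom_B(U,Y(n))$ is exact. These complexes form a tower of surjections with inverse limit $\Hom_B(U,Y)$.
\end{proof}

\subsection{Gorenstein AC-projective modules}\label{subsec-AC-projectives}

Let $\Lambda$ be a noetherian ring. The terminology of~\cite{bravo-gillespie-hovey} then takes the following form.

\begin{definition}\label{def-AC-acyclic}
A complex $P$ of projective $\Lambda$-modules is \textbf{AC-acyclic} if $I \otimes_{\Lambda} P$ is exact for every injective right $\Lambda$-module $I$. A module is \textbf{Gorenstein AC-projective} if it is isomorphic to $Z_0P$ for some exact AC-acyclic complex $P$ of projectives.
\end{definition}

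These are the \emph{projectively coresolved Gorenstein flat} modules of~\cite{saroch-stovicek}, and they are clearly Gorenstein flat. The next lemma shows that the definition agrees with the one in the introduction, so they are also Gorenstein projective. The lemma is known, see~\cite{murfet-salarian} and~\cite[Appendix~A]{bravo-gillespie-hovey}, and we recall the argument.

\begin{lemma}\label{lemma-flat test}
A complex $P$ of projective $\Lambda$-modules is AC-acyclic if and only if $\Hom_{\Lambda}(P,F)$ is exact for every flat module $F$.
\end{lemma}

\begin{proof}
Put $M^+ = \Hom_{\Z}(M,\mathbb{Q}/\Z)$. As $\Lambda$ is noetherian, this duality takes injectives to flats and flats to injectives. The isomorphism $\Hom_{\Lambda}(P,I^+) \cong (I \otimes_{\Lambda} P)^+$ gives the ``if'' part.

Now let $P$ be AC-acyclic and $F$ flat. The pure monomorphism $F \to F^{++}$ has a flat cokernel. Iterating gives an exact complex $0 \to F \to X^0 \to X^1 \to \cdots$ with flat cycles, where each $X^i$ is the dual of an injective module. Each $\Hom_{\Lambda}(P,X^i)$ is exact. The complex $X$ is the inverse limit of its quotients $X^0 \to \cdots \to X^n$, so Lemma~\ref{lemma-bounded}(1) and the fact about towers show that $\Hom_{\Lambda}(P,X)$ is exact. By Neeman's theorem~\cite[Theorem~8.6]{neeman-flat}, every chain map from a complex of projectives to an exact complex with flat cycles is null homotopic. Applied to the cone of $F \to X$, it shows that $\Hom_{\Lambda}(P,F)$ is exact as well.
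\end{proof}

For a class $\class{X}$ of modules, $\rightperp{\class{X}}$ denotes the class of all $Y$ with $\Ext^1_{\Lambda}(X,Y) = 0$ for every $X \in \class{X}$. We follow~\cite{hovey} and~\cite{gillespie-models} for the language of cotorsion pairs and abelian model structures. Section~\ref{sec-model structure} uses the results below. The first two are~\cite[Theorems~4.9 and~4.11]{saroch-stovicek}, with the first going back to~\cite[Section~8]{bravo-gillespie-hovey}. The third is~\cite[Proposition~3.8]{holm}.

\begin{theorem}\label{them-quoted}
Let $\Lambda$ be noetherian and let $\class{X}$ be the class of Gorenstein AC-projective modules.
\begin{enumerate}
\item $(\class{X},\rightperp{\class{X}})$ is a complete hereditary cotorsion pair, it is cogenerated by a set, and $\rightperp{\class{X}}$ is thick.
\item Each Gorenstein flat module $M$ fits into an exact sequence $0 \to M \to F \to G \to 0$ with $F$ flat and $G \in \class{X}$.
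\item Let $0 \to G' \to G \to M \to 0$ be exact with $G'$ and $G$ Gorenstein flat. If $\Tor_1^{\Lambda}(I,M) = 0$ for every injective right module $I$, then $M$ is Gorenstein flat.
\end{enumerate}
\end{theorem}

\subsection{Dualizing complexes}\label{subsec-dualizing}

Let $(S,\fn)$ be a complete commutative noetherian local ring, and let $E$ be the injective envelope of $S/\fn$. Then $E$ is an injective cogenerator for the category of all $S$-modules. Also $S$ has a normalized dualizing complex $D$, which we take to be a bounded complex of injective modules. For each injective $S$-module $J$, the complex $\Hom_S(D,J)$ is a bounded complex of flat modules. We use two standard isomorphisms in $\class{D}(S)$:
\begin{align}
\mathbf{R}\Gamma_{\fn}(S) &\cong \Hom_S(D,E), \label{eq-local duality} \\
D \otimes_S \Hom_S(D,J) &\cong J. \label{eq-evaluation}
\end{align}
The first is local duality~\cite[Theorem~V.6.2]{hartshorne}. For the second, since $D$ has finitely generated cohomology and $J$ is injective, the left side is isomorphic to $\Hom_S(\mathbf{R}\!\Hom_S(D,D),J)$, and $\mathbf{R}\!\Hom_S(D,D) \cong S$. Both sides of~\eqref{eq-evaluation} are bounded complexes of injectives, so they are in fact chain homotopy equivalent.

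\section{Totally acyclic complexes over Noether algebras}\label{sec-totally acyclic}

In this section we prove Theorem~\ref{them-one}. We work with one maximal ideal at a time. We do not assume that the localization of a totally acyclic complex is totally acyclic; this will come out as a consequence.

\begin{setup}
Let $\Lambda$ be a Noether algebra over $R$, and let $P$ be a complex of projective $\Lambda$-modules. Given a maximal ideal $\fm$ of $R$, let $S$ be the $\fm$-adic completion of $R$, and let $D$ and $E$ be as in Section~\ref{subsec-dualizing}. For an $S$-module, or a complex of $S$-modules, $X$ we put
\[ X_{\Lambda} = \Hom_R(\Lambda,X). \]
It carries an action of $S$ and a commuting right action of $\Lambda$, given by $(g\lambda)(\mu) = g(\lambda\mu)$.
\end{setup}

The first lemma is the key point.

\begin{lemma}\label{lemma-cech}
If $\Hom_{\Lambda}(P,\Lambda^{(\N)})$ is exact, then $D_{\Lambda} \otimes_{\Lambda} P$ is exact.
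\end{lemma}

\begin{proof}
For each $x \in R$ there is an exact sequence of $\Lambda$-modules
\[ 0 \to \Lambda[u] \xrightarrow{1 - xu} \Lambda[u] \to \Lambda[x^{-1}] \to 0, \]
and $\Lambda[u] \cong \Lambda^{(\N)}$. So $\Hom_{\Lambda}(P,\Lambda[x^{-1}])$ is exact. Choose generators $x_1, \dots, x_n$ of $\fm$ and form the \v{C}ech complex
\[ C = \bigotimes_{i=1}^n \big(R \to R[x_i^{-1}]\big). \]
Each term of $\Lambda \otimes_R C$ is a finite sum of modules of the form $\Lambda[x^{-1}]$. By Lemma~\ref{lemma-bounded}(1), the complex $\Hom_{\Lambda}(P,\Lambda \otimes_R C)$ is exact.

The cohomology of $C$ is $\fm$-power torsion. The ring $S$ is flat over $R$, and $M \to M \otimes_R S$ is bijective for each $\fm$-power torsion module $M$. So $C \to C \otimes_R S$ is a quasi-isomorphism. Since $\fm$ is maximal, $S$ is local with maximal ideal $\fn = \fm S$, and $C \otimes_R S$ represents $\mathbf{R}\Gamma_{\fn}(S)$. Now~\eqref{eq-local duality} gives $C \cong \Hom_S(D,E)$ in $\class{D}(R)$. Both are bounded complexes of flat $R$-modules. Applying $\Lambda \otimes^{\mathbf{L}}_R -$ therefore gives the first of the following isomorphisms in $\class{D}(\Lambda)$:
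\[ \Lambda \otimes_R C \cong \Lambda \otimes_R \Hom_S(D,E) \cong \Hom_S(D_{\Lambda},E). \]
The second is the $\Lambda$-linear map $\lambda \otimes f \mapsto (g \mapsto f(g(\lambda)))$. It is bijective because $\Lambda$ is finitely presented over $R$ and $E$ is injective over $S$.

By Lemma~\ref{lemma-bounded}(2) we conclude that
\[ \Hom_{\Lambda}(P,\Hom_S(D_{\Lambda},E)) \cong \Hom_S(D_{\Lambda} \otimes_{\Lambda} P,E) \]
is exact. As $E$ is an injective cogenerator for $S$-modules, $D_{\Lambda} \otimes_{\Lambda} P$ is exact.
\end{proof}

The passage from a dualizing complex to arbitrary injective modules is familiar from~\cite{jorgensen} and~\cite{iyengar-krause}. We need it in the following form.

\begin{lemma}\label{lemma-all injectives}
If $D_{\Lambda} \otimes_{\Lambda} P$ is exact, then $I_{\fm} \otimes_{\Lambda} P$ is exact for every injective right $\Lambda$-module $I$.
\end{lemma}

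\begin{proof}
Let $J$ be an injective $S$-module and put $F = \Hom_S(D,J)$, a bounded complex of flat $S$-modules. By~\eqref{eq-evaluation}, $J_{\Lambda}$ is chain homotopy equivalent to $(D \otimes_S F)_{\Lambda}$ as a complex of right $\Lambda$-modules. The latter is isomorphic to $D_{\Lambda} \otimes_S F$, because $\Lambda$ is finitely presented over $R$ and the terms of $F$ are flat. So $J_{\Lambda} \otimes_{\Lambda} P$ is chain homotopy equivalent to $(D_{\Lambda} \otimes_{\Lambda} P) \otimes_S F$. This is exact, being the tensor product of an exact complex with a bounded complex of flat modules.

Now let $I$ be an injective right $\Lambda$-module. Its localization $I_{\fm}$ is a direct limit of copies of $I$, so it is injective over the noetherian ring $\Lambda$. The module $E$ is also an injective cogenerator for $R_{\fm}$-modules. Hence there is an $R$-linear embedding $\iota$ of $I_{\fm}$ into a product $J$ of copies of $E$, and $J$ is an injective $S$-module. The map $y \mapsto (\mu \mapsto \iota(y\mu))$ embeds $I_{\fm}$ into $J_{\Lambda}$ as a right $\Lambda$-module, and this embedding splits. So $I_{\fm} \otimes_{\Lambda} P$ is a direct summand of the exact complex $J_{\Lambda} \otimes_{\Lambda} P$.
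\end{proof}

\begin{theorem}\label{them-totally acyclic}
Let $\Lambda$ be a Noether algebra. The following are equivalent for any complex $P$ of projective $\Lambda$-modules.
\begin{enumerate}
\item $\Hom_{\Lambda}(P,F)$ is exact for every flat module $F$.
\item $\Hom_{\Lambda}(P,F)$ is exact for every projective module $F$.
\item $\Hom_{\Lambda}(P,\Lambda^{(\N)})$ is exact.
\item $P$ is AC-acyclic.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2) and (2) implies (3), while (4) implies (1) by Lemma~\ref{lemma-flat test}. Assume (3) and let $I$ be an injective right module. By Lemmas~\ref{lemma-cech} and~\ref{lemma-all injectives}, the complex $(I \otimes_{\Lambda} P)_{\fm} \cong I_{\fm} \otimes_{\Lambda} P$ is exact for every maximal ideal $\fm$ of $R$. So $I \otimes_{\Lambda} P$ is exact.
\end{proof}

Applying the theorem to exact complexes gives the following.

\begin{corollary}\label{cor-GP is GF}
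Over a Noether algebra, a module is Gorenstein projective if and only if it is Gorenstein AC-projective. In particular, Gorenstein projective modules are Gorenstein flat, and the Gorenstein flat dimension of a module never exceeds its Gorenstein projective dimension.
\end{corollary}

\begin{remark}
One cannot replace $\Lambda^{(\N)}$ by $\Lambda$ in condition (3), even when $P$ is exact and $\Lambda$ is commutative. See the remark following Proposition~\ref{prop-complex}.
\end{remark}

\section{The Gorenstein projective model structure and descent}\label{sec-model structure}

We now deduce Theorem~\ref{them-two}. Let $\class{GP}$ denote the class of Gorenstein projective modules over the ring at hand.

\subsection{The Gorenstein projective model structure}

A \emph{special Gorenstein projective precover} of $M$ is an epimorphism $G \to M$ with $G \in \class{GP}$ and with kernel in $\rightperp{\class{GP}}$. Every map from a Gorenstein projective module to $M$ then factors through $G$.

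\begin{theorem}\label{them-model structure}
Let $\Lambda$ be a Noether algebra. Then $(\class{GP},\rightperp{\class{GP}})$ is a complete hereditary cotorsion pair cogenerated by a set, so every module has a special Gorenstein projective precover. There is a cofibrantly generated abelian model structure on $\Lambda$-modules, the \textbf{Gorenstein projective model structure}, with cofibrant objects $\class{GP}$, with trivial objects $\rightperp{\class{GP}}$, and with all objects fibrant. Every flat module is trivial.
\end{theorem}

\begin{proof}
Corollary~\ref{cor-GP is GF} and Theorem~\ref{them-quoted}(1) give the first statement, and show that $\rightperp{\class{GP}}$ is thick. This class contains the flat modules by Theorem~\ref{them-totally acyclic}. Any $G \in \class{GP}$ embeds into a projective module with cokernel in $\class{GP}$, and the embedding splits if $G$ also lies in $\rightperp{\class{GP}}$. Hence $\class{GP} \cap \rightperp{\class{GP}}$ is the class of projective modules. Hovey's correspondence~\cite[Theorem~2.2]{hovey} now gives the model structure. It is cofibrantly generated by~\cite[Section~6]{hovey}, as both of its cotorsion pairs are cogenerated by sets.
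\end{proof}

\subsection{Flat base change and descent}

Taking $S = R_{\mathfrak{p}}$ in the next result shows that Gorenstein projective modules localize.

\begin{proposition}\label{prop-base change}
Let $\Lambda$ be a Noether algebra over $R$, and let $S$ be a flat commutative $R$-algebra. If $M$ is a Gorenstein projective $\Lambda$-module, then $S \otimes_R M$ is a Gorenstein projective module over $S \otimes_R \Lambda$.
\end{proposition}

\begin{proof}
Write $M = Z_0P$ with $P$ totally acyclic. Then $S \otimes_R P$ is an exact complex of projectives having $S \otimes_R M$ as a cycle. A projective module $F$ over $S \otimes_R \Lambda$ is flat over $\Lambda$. So $\Hom_{S \otimes_R \Lambda}(S \otimes_R P,F) \cong \Hom_{\Lambda}(P,F)$ is exact by Theorem~\ref{them-totally acyclic}.
\end{proof}

Raynaud and Gruson showed that projectivity descends along faithfully flat maps of commutative rings; see~\cite{raynaud-gruson} and~\cite[Tag~05A9]{stacks}. We can now prove the Gorenstein version for noetherian rings.

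\begin{theorem}\label{them-descent}
Let $R \to S$ be a faithfully flat map of commutative noetherian rings. An $R$-module $M$ is Gorenstein projective if and only if $S \otimes_R M$ is a Gorenstein projective $S$-module.
\end{theorem}

\begin{proof}
One direction is Proposition~\ref{prop-base change}. For the other, let $\class{M}$ be the class of $R$-modules $N$ such that $S \otimes_R N$ is Gorenstein flat over $S$. We first check that each $N \in \class{M}$ is Gorenstein flat.

Injective $S$-modules are injective over $R$. An injective $R$-module $I$ embeds into $S \otimes_R I$, so it is an $R$-linear direct summand of an injective $S$-module. It follows that $\Tor^R_i(I,N) = 0$ for $i > 0$. Next, $N$ embeds into $S \otimes_R N$, and hence into a flat $R$-module. So a flat preenvelope $N \to F$, which exists by~\cite[Proposition~6.5.1]{enochs-jenda-book}, is a monomorphism. Since $I^+$ is flat, $\Hom_R(F,I^+) \to \Hom_R(N,I^+)$ is onto. This means that $I \otimes_R N \to I \otimes_R F$ is injective, so $\Tor_1^R(I,F/N) = 0$. By Theorem~\ref{them-quoted}(3), applied over $S$, we have $F/N \in \class{M}$. Repeat this construction and splice the result with a free resolution of $N$. We get an exact complex of flat modules which has $N$ as a cycle and stays exact after tensoring with any injective module.

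Now suppose that $S \otimes_R M$ is Gorenstein projective. Then $M \in \class{M}$ by Corollary~\ref{cor-GP is GF}, so $M$ is Gorenstein flat. Theorem~\ref{them-quoted}(2) gives an exact sequence $0 \to M \to F \to G \to 0$ with $F$ flat and $G$ Gorenstein projective. By Proposition~\ref{prop-base change}, the flat module $S \otimes_R F$ is an extension of two Gorenstein projective $S$-modules. So it is both cofibrant and trivial in Theorem~\ref{them-model structure}, which means that it is projective. By descent $F$ is projective. Finally $M \in \class{GP}$, because the cotorsion pair $(\class{GP},\rightperp{\class{GP}})$ is hereditary.
\end{proof}

In particular, Gorenstein projectivity is a local property of quasi-coherent sheaves on any locally noetherian scheme. If it holds on the members of one affine open cover, then it holds on every affine open subset.

\section{A noetherian quantum torus of infinite rank}\label{sec-torus}

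The goal of this section is a noetherian domain which is free over commutative Laurent polynomial rings in arbitrarily many variables. We refer to~\cite{goodearl-warfield} for skew Laurent rings and Ore localization.

\begin{setup}
Let $k$ be a field which is not algebraic over a finite field. It contains $\mathbb{Q}$ or a rational function field, so $k^{\times}$ contains a free abelian group of infinite rank. Partition $\N$ into consecutive intervals $N_1, N_2, \dots$ with $|N_n| = n$, called \emph{blocks}. For $i < j$ in the same block put $q_{ij} = 1$. For $i < j$ in different blocks choose $q_{ij} \in k^{\times}$, in such a way that all of these elements together are multiplicatively independent. In characteristic zero they may be distinct prime numbers. Let $B$ be the $k$-algebra generated by invertible elements $x_i$, for $i \in \N$, subject to
\[ x_ix_j = q_{ij}x_jx_i \qquad (i < j). \]
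\end{setup}

The ordered monomials $x^a$, for $a \in \Z^{(\N)}$, form a basis of $B$. For a finite set $I \subseteq \N$, let $B_I$ be the span of the $x^a$ with $a \in \Z^I$. It is an iterated skew Laurent ring, and hence a noetherian domain. Let $Q_I$ be its division ring of fractions. Then $B$ is a domain with division ring of fractions $Q = \bigcup_I Q_I$. Let $\Gamma_I \subseteq k^{\times}$ be the subgroup generated by the $q_{ij}$ with $i,j \in I$. Note that $x^ax^b \in \Gamma_I\, x^{a+b}$ for $a,b \in \Z^I$.

Let $J \subseteq I$. Conjugation by a monomial preserves $B_J$ and $Q_J$, so
\begin{equation}\label{eq-localization}
B_I \otimes_{B_J} Q_J = \bigoplus_{a \in \Z^{I \setminus J}} x^aQ_J
\end{equation}
is a subring of $Q_I$. It is the Ore localization of $B_I$ at the nonzero elements of $B_J$. The same holds with $B$ in place of $B_I$.

\subsection{Twisting torsion modules}

Fix a finite set $I$. A right $B_I$-module $M$ is \emph{torsion} if $M \otimes_{B_I} Q_I = 0$. It is \emph{uniform} if it is nonzero and any two nonzero submodules have nonzero intersection. Each homomorphism $\chi : \Z^I \to k^{\times}$ defines an automorphism $\tau_{\chi}$ of $B_I$ by $\tau_{\chi}(x^a) = \chi(a)x^a$. We call an additive map $\phi$ between right $B_I$-modules \emph{$\tau_{\chi}$-semilinear} if $\phi(mb) = \phi(m)\tau_{\chi}(b)$ for all $m$ and $b$.

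\begin{definition}\label{def-generic}
We say that $\chi : \Z^I \to k^{\times}$ is \textbf{generic} if $\chi(a) \notin \Gamma_I$ for all $a \neq 0$.
\end{definition}

\begin{proposition}\label{prop-twist}
Let $M$ be a finitely generated uniform torsion right $B_I$-module, and let $\chi$ be generic. Then there is no $\tau_{\chi}$-semilinear bijection between two nonzero submodules of $M$.
\end{proposition}

\begin{proof}
Write $\tau = \tau_{\chi}$ and suppose that $\phi : N \to N'$ is such a bijection. We first pass to a finite dimensional vector space over a division ring, and then compare determinants.

For $J \subseteq I$ and a submodule $L \subseteq M$, let $r_J(L)$ be the dimension of $L \otimes_{B_J} Q_J$ over $Q_J$. It is a nonnegative integer or $\infty$, and it is monotone in $L$. For each $J$, choose a nonzero submodule on which $r_J$ is as small as possible. The intersection $M_0$ of these finitely many submodules is nonzero, since $M$ is uniform. Then $r_J(L) = r_J(M_0)$ for all $J$ and all nonzero $L \subseteq M_0$. Replacing $N$ with $\phi^{-1}(\phi(N \cap M_0) \cap M_0)$, which is nonzero by uniformity, we may assume that $N$ and $N'$ lie in $M_0$.

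We have $r_{\emptyset}(M_0) \neq 0$ and $r_I(M_0) = 0$. Choose $J$ maximal such that $r = r_J(M_0)$ is nonzero; thus $J \neq I$. Put $V = M_0 \otimes_{B_J} Q_J$. This is a finitely generated module over the ring~\eqref{eq-localization}.

We claim that $r$ is finite. Let $i \in I \setminus J$. By maximality of $J$, each element of $M_0$ is killed by a nonzero element of $B_{J \cup \{i\}}$. By the division algorithm, its image in $V$ generates a module over the skew Laurent ring $Q_J[x_i^{\pm 1}]$ which has finite dimension over $Q_J$. These images span $V$. So for each finite dimensional subspace $W \subseteq V$, the subspace $\sum_{n \in \Z} Wx_i^n$ is finite dimensional too. Start with the span of a finite generating set of $V$, and apply this once for each $i \in I \setminus J$. The result is all of $V$, which proves the claim.

Comparing dimensions, we get $N \otimes_{B_J} Q_J = V = N' \otimes_{B_J} Q_J$. The automorphism $\tau$ preserves $B_J$, so it extends to the ring~\eqref{eq-localization}, and $\phi$ induces a $\tau$-semilinear bijection $V \to V$. Fix $i \in I \setminus J$, let $\epsilon_i \in \Z^I$ be the corresponding basis vector, and let $\sigma$ be the automorphism $d \mapsto x_i^{-1}dx_i$ of $Q_J$. Choose a basis of $V$, written as a row $e$. There are matrices $X,Y \in \GL_r(Q_J)$ with $ex_i = eX$ and $\phi(e) = eY$. On one hand $\phi(ex_i) = \phi(eX) = eY\tau(X)$. On the other hand $\phi(ex_i) = \chi(\epsilon_i)\,eYx_i = \chi(\epsilon_i)\,eX\sigma(Y)$. Hence
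\begin{equation}\label{eq-matrices}
Y\,\tau(X) = \chi(\epsilon_i)\, X\, \sigma(Y).
\end{equation}

Order $\Z^J$ lexicographically. If $0 \neq b \in B_J$ has leading term $cx^a$, put $\ell(b) = c\,\Gamma_I \in k^{\times}/\Gamma_I$ and $\delta(b) = a \in \Z^J$. Both maps are homomorphisms of monoids, so they extend to homomorphisms from $Q_J^{\times}$ to these abelian groups. Compose them with the Dieudonn\'e determinant $\GL_r(Q_J) \to Q_J^{\times}/[Q_J^{\times},Q_J^{\times}]$. We get homomorphisms on $\GL_r(Q_J)$, which we again call $\ell$ and $\delta$. For all $Z \in \GL_r(Q_J)$ we have, in $k^{\times}/\Gamma_I$,
\[ \ell(\sigma(Z)) = \ell(Z) \qquad \text{and} \qquad \ell(\tau(Z)) = \ell(Z)\,\chi(\delta(Z)). \]
Indeed, these identities hold for nonzero elements of $B_J$, because $\sigma$ multiplies $x^a$ by an element of $\Gamma_I$ and $\tau$ multiplies it by $\chi(a)$. So they hold for diagonal matrices. They are trivial for elementary matrices, and the diagonal and elementary matrices generate $\GL_r(Q_J)$.

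Applying $\ell$ to~\eqref{eq-matrices} and cancelling $\ell(X)\ell(Y)$ gives $\chi(r\epsilon_i - \delta(X)) \in \Gamma_I$. But $r\epsilon_i - \delta(X) \neq 0$, since $r > 0$ and $\delta(X) \in \Z^J$. This contradicts the assumption that $\chi$ is generic.
\end{proof}

\subsection{The ascending chain condition}

Now let $I = N_1 \cup \cdots \cup N_n$ for some $n$. Then $B$ is a free left $B_I$-module on the monomials $x^g$ with $g \in \Z^{(\N \setminus I)}$. For $b \in B_I$ we have
\[ x^gb = \tau_{\chi_g}(b)\,x^g, \qquad \text{where} \quad \chi_g(a) = \prod_{i \in I,\ j \notin I} q_{ij}^{-a_ig_j}. \]
The $q_{ij}$ in this product are multiplicatively independent modulo $\Gamma_I$. So $\chi_g$ is generic whenever $g \neq 0$.

\begin{lemma}\label{lemma-intersection}
Let $M$ be a finitely generated uniform torsion right $B_I$-module. Then each nonzero $B$-submodule $L$ of $M \otimes_{B_I} B$ contains $N \otimes_{B_I} B$ for some nonzero submodule $N \subseteq M$.
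\end{lemma}

\begin{proof}
Choose a nonzero $y = \sum_g m_g \otimes x^g$ in $L$ with as few nonzero terms as possible. After multiplying by a monomial we may assume $m_0 \neq 0$. Suppose that $m_h \neq 0$ for some $h \neq 0$. For $b \in B_I$ we have $yb = \sum_g m_g\tau_{\chi_g}(b) \otimes x^g$. By the choice of $y$,
\[ m_0b = 0 \iff yb = 0 \iff m_h\tau_{\chi_h}(b) = 0. \]
So $m_0b \mapsto m_h\tau_{\chi_h}(b)$ is a well-defined $\tau_{\chi_h}$-semilinear bijection $m_0B_I \to m_hB_I$. This contradicts Proposition~\ref{prop-twist}. Thus $y = m_0 \otimes 1$, and we take $N = m_0B_I$.
\end{proof}

\begin{theorem}\label{them-noetherian}
The domain $B$ is left and right noetherian.
\end{theorem}

\begin{proof}
With $I$ as above, we claim that $M \otimes_{B_I} B$ is a noetherian $B$-module for each finitely generated torsion right $B_I$-module $M$. By noetherian induction we may assume that $M \neq 0$ and that the claim holds for all proper quotients of $M$. If $M$ is not uniform, then it embeds into the direct sum of two proper quotients, and the claim follows since $B$ is flat over $B_I$. If $M$ is uniform, then Lemma~\ref{lemma-intersection} shows that each proper quotient of $M \otimes_{B_I} B$ is a quotient of $(M/N) \otimes_{B_I} B$ for some $N \neq 0$. So all proper quotients of $M \otimes_{B_I} B$ are noetherian, and therefore the module itself is noetherian.

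A nonzero right ideal of $B$ contains a nonzero element $b$ of $B_I$, for some $I$ of the above form. The module $B_I/bB_I$ is torsion, so $B/bB \cong (B_I/bB_I) \otimes_{B_I} B$ is noetherian. Hence every ascending chain of right ideals stops. The opposite ring of $B$ is given by the same construction with parameters $q_{ij}^{-1}$, so $B$ is also left noetherian.
\end{proof}

\section{A Gorenstein projective module which is not Gorenstein flat}\label{sec-counterexample}

We finish by proving Theorem~\ref{them-three}. First we show that, over a large field, all Ext groups from $Q$ to a free $B$-module vanish. Then we turn this vanishing into a totally acyclic complex.

\subsection{Vanishing of Ext into free modules}

For a ring homomorphism $C \to L$, an $L$-module $K$, and a $C$-module $F$, there is the first quadrant change of rings spectral sequence
\begin{equation}\label{eq-change of rings}
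\Ext^p_L(K,\Ext^q_C(L,F)) \Longrightarrow \Ext^{p+q}_C(K,F).
\end{equation}
Gruson~\cite{gruson} determined the degrees in which the Ext groups from a rational function field to its polynomial ring vanish. We need a statement of this kind for free modules of any rank, so we give a proof.

\begin{lemma}\label{lemma-gruson}
Let $n \geq 1$ and let $k$ be any field with $|k| \geq \aleph_{n-1}$. Let $K$ be the fraction field of the commutative ring $C = k[x_1^{\pm 1}, \dots, x_n^{\pm 1}]$. Then $\Ext^i_C(K,F) = 0$ for all $i < n$ and all free $C$-modules $F$.
\end{lemma}

\begin{proof}
For $n = 1$ this says that $F$ has no nonzero divisible submodule. Let $n > 1$ and choose a subfield $k' \subseteq k$ of cardinality $\kappa = \aleph_{n-2}$. Put $C' = k'[x_1^{\pm 1}, \dots, x_{n-1}^{\pm 1}]$ and let $K'$ be its fraction field. Consider the additive functor
\[ \Phi(W) = \Ext^{n-1}_{C'}(K',C' \otimes_{k'} W) \]
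on $k'$-vector spaces. It preserves injections, since these split.

Write $x = x_n$ and $F = C^{(\Omega)}$. Then $F = C' \otimes_{k'} W$ with $W = k[x^{\pm 1}]^{(\Omega)}$. Let $L = C \otimes_{C'} K'$, a subring of $K$. As $C$ is free over $C'$, we have $\Ext^q_C(L,F) \cong \Ext^q_{C'}(K',F)$, and by induction this vanishes for $q < n-1$. So~\eqref{eq-change of rings} gives $\Ext^i_C(K,F) = 0$ for $i < n-1$, and
\[ \Ext^{n-1}_C(K,F) \cong \Hom_L(K,\Phi(W)). \]
Here $k[x^{\pm 1}]$ acts on $\Phi(W)$ through its action on $W$. An element $\xi$ in the image of a map $K \to \Phi(W)$ is divisible by $x - a$ for every $a \in k^{\times}$. It remains to show that such a $\xi$ is zero.

The $C'$-module $K'$ has a free resolution whose terms have rank at most $\kappa$. So a cocycle representing $\xi$ is given by at most $\kappa$ elements of $F$. Their coefficients lie in a field $k''$ of cardinality $\kappa$ with $k' \subseteq k'' \subseteq k$. Let $\iota$ be the inclusion of $W'' = k''[x^{\pm 1}]^{(\Omega)}$ into $W$. Then $\xi = \Phi(\iota)(\xi'')$ for some $\xi'' \in \Phi(W'')$.

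Since $|k| > \kappa$, some $a \in k$ is transcendental over $k''$. Let $v : W \to k^{(\Omega)}$ be evaluation at $x = a$. It kills $(x-a)W$, and $\xi$ is divisible by $x - a$, so $\Phi(v\iota)(\xi'') = \Phi(v)(\xi) = 0$. But $v\iota$ is injective by the choice of $a$. Hence $\xi'' = 0$, and so $\xi = 0$.
\end{proof}

\begin{theorem}\label{them-vanishing}
Let $B$ and $Q$ be as in Section~\ref{sec-torus}, and assume $|k| \geq \aleph_{\omega}$. Then $\Ext^i_B(Q,F) = 0$ for all $i \geq 0$ and all free $B$-modules $F$.
\end{theorem}

\begin{proof}
Choose $n > i$. The variables of the block $N_n$ commute, so $C = B_{N_n}$ is a commutative Laurent polynomial ring in $n$ variables. Let $K$ be its fraction field. As noted after~\eqref{eq-localization}, $L = B \otimes_C K$ is a subring of $Q$. The ring $B$ is free over $C$ on both sides. So $\Ext^q_B(L,F) \cong \Ext^q_C(K,F)$, and this vanishes for $q < n$ by Lemma~\ref{lemma-gruson}. Now apply~\eqref{eq-change of rings} to the homomorphism $B \to L$ and the $L$-module $Q$.
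\end{proof}

\subsection{The totally acyclic complex}

Let $A = k[t^3,t^4,t^5] = k + t^3k[t]$. Its maximal ideal $\fn = t^3k[t]$ is isomorphic to $k[t]$ as an $A$-module. Put $s = t^3$. Then $A$ is free over $k[s]$ with basis $1,t^4,t^5$, and we set $\omega = \Hom_{k[s]}(A,k[s])$.

\begin{lemma}\label{lemma-curve}
Let $Z$ be the $A$-module $k[t]^{(\N)}$.
\begin{enumerate}
\item There is an exact sequence $0 \to Z \to A^{(\N)} \to Z \to 0$.
\item $\Tor_1^A(\omega,Z) \neq 0$.
\item $\Ext^1_A(k[t],A)$ is finite dimensional over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), consider the epimorphism $A^3 \to k[t]$ sending $(a_0,a_1,a_2)$ to $a_0 + a_1t + a_2t^2$. Comparing coefficients of $1$, $t$ and $t^2$ shows that its kernel lies in $\fn^{\oplus 3}$. So it is the kernel of a $k[t]$-linear epimorphism $\fn^{\oplus 3} \to \fn$, and is free of rank two over $k[t]$. Now take the direct sum of countably many copies of $0 \to k[t]^2 \to A^3 \to k[t] \to 0$.

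For (2), we have $\Tor_1^A(\omega,k[t]) \cong \Tor_2^A(\omega,A/\fn)$. If this vanished, then $\omega_{\fn}$ would have finite projective dimension. It has depth one, so it would be free by the Auslander--Buchsbaum formula. Then $\omega/s\omega \cong \Hom_k(A/sA,k)$ would be free over $A/sA \cong k[y,z]/(y,z)^2$. But it has dimension three and needs two generators.

For (3), the module is finitely generated over $A$. It is killed by a power of $s$, because $A[s^{-1}] = k[t^{\pm 1}]$.
\end{proof}

Splicing copies of the sequence in (1) gives an exact complex $T$ of free $A$-modules. Its terms and differentials are the same in every degree, and all of its cycles are isomorphic to $Z$.

In the next proposition, $B$ may be any noetherian domain which is a $k$-algebra, and $Q$ is its division ring of fractions. Put
\[ \Lambda = B \otimes_k A = B + t^3B[t]. \]
This is a subring of the domain $B[t]$, and it is free of rank three over $B[s]$ on both sides. So $\Lambda$ is a noetherian domain. Let $U$ be a free resolution of the left $B$-module $Q$, and put
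\[ P = U \otimes_k T. \]
It is a complex of free $\Lambda$-modules, and it is exact because $T$ is contractible as a complex of vector spaces.

\begin{proposition}\label{prop-complex}
With this notation, the following hold.
\begin{enumerate}
\item Let $\Omega$ be a set such that $\Ext^i_B(Q,B^{(\Omega)}) = 0$ for all $i \geq 0$. Then $\Hom_{\Lambda}(P,\Lambda^{(\Omega)})$ is exact.
\item The module $G = Z_0P$ has infinite Gorenstein flat dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), adjunction gives $\Hom_{\Lambda}(P,\Lambda^{(\Omega)}) \cong \Hom_B(U,Y)$, where $Y$ is the complex of $B$-modules $\Hom_A(T,B^{(\Omega)} \otimes_k A)$. Since $k[t]$ is finitely generated over the noetherian ring $A$, for every $j$ we have isomorphisms of $B$-modules
\[ H^jY \cong \Ext^1_A(Z,B^{(\Omega)} \otimes_k A) \cong \prod_{\N} \Big( B^{(\Omega)} \otimes_k \Ext^1_A(k[t],A) \Big). \]
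By Lemma~\ref{lemma-curve}(3) this is a product of copies of $B^{(\Omega)}$. So $\Ext^i_B(Q,H^jY) = 0$ for all $i$ and $j$, and Lemma~\ref{lemma-orthogonal cohomology} applies.

For (2), consider the right $\Lambda$-module
\[ N = Q \otimes_k \omega \cong \Hom_{B[s]}(\Lambda,Q[s]). \]
We claim that it has injective dimension at most one. The principal ideal domain $Q[s]$ has injective dimension at most one over itself. It is flat as a left $B[s]$-module, so injective right $Q[s]$-modules are injective over $B[s]$. Finally, the functor $\Hom_{B[s]}(\Lambda,-)$ is exact and preserves injectives. This proves the claim.

Now $N \otimes_{\Lambda} P \cong (Q \otimes_B U) \otimes_k (\omega \otimes_A T)$. The homology of $Q \otimes_B U$ is $Q \otimes_B Q \cong Q$, concentrated in degree zero. So for all $j \geq 1$, the K\"unneth formula and Lemma~\ref{lemma-curve}(2) give
\[ \Tor_j^{\Lambda}(N,G) \cong H_{j+1}(N \otimes_{\Lambda} P) \cong Q \otimes_k \Tor_1^A(\omega,Z) \neq 0. \]
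Suppose that $G$ had a resolution of length $m$ by Gorenstein flat modules. Then $\Tor_j^{\Lambda}(I,G) = 0$ for all $j > m$ and all injective right modules $I$. By the claim we would have $\Tor_j^{\Lambda}(N,G) = 0$ for $j > m$, a contradiction.
\end{proof}

\begin{remark}
Take $B = k[[u]]$. Then $\Ext^i_B(Q,B) = 0$ for all $i$, because $B$ is $u$-adically complete. So over the commutative noetherian ring $\Lambda = k[[u]][t^3,t^4,t^5]$, both $P$ and $\Hom_{\Lambda}(P,\Lambda)$ are exact, while $P$ is not AC-acyclic. Thus the test module in Theorem~\ref{them-totally acyclic}(3) must have infinite rank.
\end{remark}

\begin{theorem}\label{them-counterexample}
Let $k$ be a field which is not algebraic over a finite field, and let $B$ be the quantum torus of Section~\ref{sec-torus}. Then $\Lambda_k = B + t^3B[t]$ is a left and right noetherian domain of countable dimension over $k$, and the following hold.
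\begin{enumerate}
\item If $|k| \geq \aleph_{\omega}$, then $\Lambda_k$ has a Gorenstein projective module of infinite Gorenstein flat dimension. In particular, this module is neither Gorenstein flat nor Gorenstein AC-projective.
\item If $|k| < \aleph_{\omega}$, then every Gorenstein projective $\Lambda_k$-module is Gorenstein AC-projective, and hence Gorenstein flat.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{them-noetherian}, $B$ is a noetherian domain, and hence so is $\Lambda_k$. If $|k| \geq \aleph_{\omega}$, then Theorem~\ref{them-vanishing} shows that Proposition~\ref{prop-complex}(1) applies to every set $\Omega$. So $P$ is totally acyclic and $Z_0P$ is Gorenstein projective. Its Gorenstein flat dimension is infinite by Proposition~\ref{prop-complex}(2).

Part (2) is the known case. If $|k| = \aleph_m$ with $m$ finite, then $|\Lambda_k| = \aleph_m$. Over a ring of this cardinality every flat module has projective dimension at most $m+1$, by~\cite{gruson-jensen}. So a totally acyclic complex stays exact under $\Hom_{\Lambda_k}(-,F)$ for each flat $F$, and Lemma~\ref{lemma-flat test} applies.
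\end{proof}

The argument for (2) works over every noetherian ring of cardinality less than $\aleph_{\omega}$. So taking $|k| = \aleph_{\omega}$ gives a noetherian counterexample of the least possible cardinality.

\begin{remark}
Theorem~\ref{them-counterexample} shows that our proof of Theorem~\ref{them-model structure} cannot be extended to all noetherian rings. It does not decide whether Gorenstein projective precovers exist over $\Lambda_k$ when $|k| \geq \aleph_{\omega}$.
\end{remark}

\end{document}
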